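\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\IR{\mathbb R}
\def\IZ{\mathbb Z}
\def\T{\mathsf t}
\def\X{\mathsf x}
\def\eps{\varepsilon}
\def\cT{\mathcal T}
\def\cD{\mathcal D}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\Large A last passage representation
\vskip 10pt
for the stochastic wave equation:
\vskip 10pt
power-law fluctuations and superdiffusivity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begingroup
\renewcommand\thefootnote{}
\footnotetext{MSC 2020 Subject Classifications. Primary: 60H15; Secondary: 60K37, 60H07.

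Keywords and phrases. Hyperbolic Anderson model, last passage percolation,
fluctuation exponent, superdiffusivity, Lorentz invariance.}
\endgroup

\begin{abstract}
We study the one-dimensional wave equation whose potential is a space-time white
noise. Although its solutions change sign, we show that the logarithm of the modulus
of the Green's function satisfies the rules of planar last passage percolation, with
errors smaller than any power of the time $t$. We use this to prove that, for constant
initial data, the fluctuations of $\log|u(t,x)|$ are of order at least $t^{1/5-\eps}$
and at most $t^{1/2}$. We also prove that the peak of the wave emitted by a point source
moves superdiffusively, with wandering exponent between $3/5$ and $3/4$.
\end{abstract}

\section{Introduction}\label{intro}

This paper is about the typical behaviour, at large times, of the hyperbolic Anderson
model
\begin{equation}\label{ham}
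 \frac{\partial^2u}{\partial t^2}=\frac{\partial^2u}{\partial x^2}+\lambda\,u\,\dot W,
 \qquad t>0,\ x\in\IR .
\end{equation}
Here $\dot W$ is Gaussian space-time white noise, $\lambda\ne0$ is fixed, and the
equation is understood as in Walsh \cite{walsh}. Let $u$ be the solution with initial
position $1$ and initial velocity $0$. Let $g$ be the solution with initial position
$0$ and initial velocity $2\delta_0$, and let $X_t$ be the leftmost point of $[-t,t]$
at which $|g(t,\cdot)|$ is largest.

The Feynman-Kac-type formula of Dalang, Mueller and Tribe \cite{DMT} gives access to
the moments of such equations. Moments, however, may be carried by rare realizations of
the noise. For the heat equation, the classical Feynman-Kac formula also describes a
typical realization, because it exhibits the solution as the partition function of a
directed polymer. One then asks how much the logarithm of the solution fluctuates, and
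how far its peak wanders. We take up these two questions for (\ref{ham}). Theorems
\ref{fluct} and \ref{super} state that, for every $\eps>0$ and all large $t$,
\begin{equation}\label{res1}
 t^{2/5-\eps}\le \Var\log|u(t,x)|\le Ct,
\end{equation}
\begin{equation}\label{res2}
 t^{3/5-\eps}\le \sup_{t/4\le s\le 2t}E|X_s|\le t^{3/4+\eps}.
\end{equation}

Let us first explain these bounds informally. Iterating Duhamel's formula expresses the
Green's function $Z(a,b)$ between two space-time points as a sum over causal chains
from $a$ to $b$. The weight of a chain is the product of the values of the noise along
it, so it has a random sign, and there is no polymer measure. We show that cancellations
rarely have much effect on $\log|Z|$, in the sense that
\begin{equation}\label{lppinf}
 \log|Z(a,b)|=\max_z\big(\log|Z(a,z)|+\log|Z(z,b)|\big)+O(t^{\eps}),
\end{equation}
where $z$ runs over a line of constant time between $a$ and $b$. This is the
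composition rule of last passage percolation. Lorentz invariance identifies the limit
shape as $\gamma\sqrt{t^2-x^2}$. A detour to distance $w$ therefore costs about $w^2/t$,
and fluctuations of size $v$ allow detours with $w^2\le tv$.

Now increase the variance of the noise by a small fraction $\alpha$. By scaling, this
adds an amount of order $\alpha t$ to the logarithm. Only the noise in a tube of width
$w$ should matter. If, moreover, only its averages over unit cells mattered, then the
change would cost an entropy of order $\alpha^2tw$. Taking $\alpha=(tw)^{-1/2}$ would
give $v\ge(t/w)^{1/2}$, hence $v\ge t^{1/5}$. Comparing two Lorentz frames would give
$w\ge t^{3/5}$ in the same way.

The last step is the delicate one. A change of variance is singular for white noise,
$\log|Z|$ is neither monotone nor convex in the noise, and its derivatives involve the
non-integrable factor $1/Z$. We change the variance in one thin characteristic strip at
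a time. This is the same as widening the strip, so the effect on $E\log|Z|$ is known.
We then show that $Z$ is almost Gaussian as a function of the noise in the strip, which
allows us to integrate by parts through the zeros of $Z$.

Section \ref{series} introduces the series for $Z$ and estimates the probability that
$Z$ is small. The representation (\ref{lppinf}) is proved in Section \ref{lpp}. Section
\ref{resp} treats the change of variance, and Section \ref{expo} contains the proofs of
(\ref{res1}) and (\ref{res2}).

We close with some remarks on earlier work. Intermittency of the moments for wave
equations was proved by Dalang and Mueller \cite{DM} with the formula of \cite{DMT}.
For (\ref{ham}), see Conus, Joseph, Khoshnevisan and Shiu \cite{CJKS} and Chen and
Dalang \cite{CD}. Exact moment asymptotics for various noises appear in \cite{BS} and,
very recently, in Balan, Chen and Wang \cite{BCW}. We know of no previous result on
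the large-time fluctuations of $\log|u|$ or on the position of the peak. In physics,
sums over directed paths with random signs go back to \cite{NSS,MKSW}. They are
expected to have the Kardar-Parisi-Zhang exponents, $1/3$ for fluctuations and $2/3$
for wandering. These values are known for the heat equation with white noise
\cite{BQS}, by means of its explicit invariant measure. We do not obtain them here.

Our exponents are those that were found for positive models without exact solvability
by Newman and Piza \cite{NP}, Licea, Newman and Piza \cite{LNP}, W\"uthrich \cite{Wu},
Petermann \cite{Pe} and Mejane \cite{Me}; see also \cite{BTV}. We borrow from these
works the perturbation in a tube, the use of an exact symmetry to get curvature, and
the comparison of two tilted point-to-line problems. Their proofs depend on positivity
and on monotonicity in the environment. Proposition \ref{line}(c) adapts the
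straightness argument of Newman \cite{Ne}. Lemma \ref{small} is in the spirit of the
sublevel set estimates of \cite{CW,NSV}, and uses a Gaussian rotation as in \cite{Ka}.

\section{Series representation and small values}\label{series}

\subsection{Characteristic coordinates}

Dilating space-time and changing the sign of $W$, we may assume that $\lambda=\sqrt2$.
We identify the point $\langle t,x\rangle$ of space-time with
$z=(\xi,\eta)=(\frac{t+x}2,\frac{t-x}2)$, and write
\[
 \T(z)=\xi+\eta,\qquad \X(z)=\xi-\eta,\qquad
 \tau(z)=2\sqrt{\xi\eta}=\sqrt{\T(z)^2-\X(z)^2}\quad(z\ge0).
\]
The causal order is the coordinatewise order. We let $[a,b]=\{z:a\le z\le b\}$,
$e_1=(1,0)$ and $e_2=(0,1)$. From now on, $W$ is a standard white noise in the
variables $(\xi,\eta)$. Translations and the boosts
$B_\theta(\xi,\eta)=(e^\theta\xi,e^{-\theta}\eta)$ preserve both the order and the law
of $W$.

For a bounded Borel set $D$, define
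\begin{equation}\label{Z}
 Z(D)=1+\sum_{n\ge1}\int_{D^n}1_{\{z_1<\dots<z_n\}}W(dz_1)\cdots W(dz_n),
 \qquad F(D)=\log|Z(D)|.
\end{equation}
If $D$ lies in a rectangle of area $A$, the $n$-th term has variance at most
$A^n/n!^2$. We abbreviate $Z([a,b])$ and $F([a,b])$ to $Z(a,b)$ and $F(a,b)$. Let
$D_{\le z}=\{z'\in D:z'\le z\}$, and define $D_{\ge z}$ similarly. Sorting the chains
by their last or first point gives
\begin{equation}\label{ito}
 Z(D)=1+\int_DZ(D_{\le z})W(dz)=1+\int_DZ(D_{\ge z})W(dz).
\end{equation}
These are forward and backward It\^o integrals in either of the variables $\xi,\eta$.
The Malliavin derivative \cite{Nu} is
\begin{equation}\label{der}
 \nabla_zZ(D)=1_D(z)\,Z(D_{\le z})\,Z(D_{\ge z}).
\end{equation}
The first identity in (\ref{ito}) is the mild form of (\ref{ham}). Therefore
\[
 g(t,x)=Z(0,\langle t,x\rangle)\quad(|x|\le t),\qquad
 u(t,x)\overset{\rm law}=Z(\Delta_t),\qquad \Delta_t=\{z\ge0:\T(z)\le t\},
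\]
where for $u$ we have reflected the backward light cone.

Throughout, $t$ is a large parameter and all points lie in $[-3t,3t]^2$. An event holds
{\em with overwhelming probability} (w.o.p.) if its complement has probability
$O(t^{-k})$ for every $k$, uniformly in the deterministic points and sets involved. We
write $Y\prec Y'$ if, for every $\eps>0$, $Y\le t^\eps Y'$ w.o.p. We also write
\[
 Y\lesssim Y'\ \mbox{ if }\ Y-Y'\prec1,\qquad\qquad
 Y\approx Y'\ \mbox{ if }\ |Y-Y'|\prec1 .
\]
Such a relation holds {\em simultaneously} if the exceptional event does not depend on
the points. A {\em net} is a deterministic set of mesh $t^{-3}$ with polynomially many
elements, so that relations which hold at each point hold simultaneously on a net. All
the logarithms below have moments that grow at most polynomially in $t$, so exceptional
events can be ignored in their expectations. Constants are denoted by $c$ and $C$.

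By hypercontractivity and Kolmogorov's criterion, $Z(D\cap[a,b])$ has a version that is
continuous in $(a,b)$, and its supremum has $L^p$-norm at most $e^{C_pt}$. This supplies
the a priori bounds required in the next lemma.

\begin{lem}\label{mart}
(a) Let $N$ be a continuous martingale with values in a Hilbert space, whose total
quadratic variation $A$ is at most $e^{t^2}$ w.o.p. Then $\sup|N-N_0|^2\prec1+A$. If $N$
is real, the supremum of its local times is $\prec(1+A)^{1/2}$.

(b) Let $Y$ be a continuous random field on a box in $\IR^d$ with sides $O(t)$, which
is a forward or backward martingale in each coordinate. Suppose that the densities of
all these quadratic variations are bounded by a random variable $\rho$, with
$1\le\rho\le e^{t^2}$ w.o.p. Then $|Y(y)-Y(y')|\prec\rho^{1/2}|y-y'|^{1/3}$,
simultaneously for $|y-y'|\le1$.
\end{lem}

\begin{proof}
For (a), stop $N$ when its quadratic variation reaches $2^i$, for $0\le i\le2t^2$. Apply
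Burkholder's inequality, and the fact that the maximal local time of Brownian motion at
time $1$ has all moments. For (b), if $y,y'$ are neighbours in the grid of mesh
$2^{-j}$, then
\[
 P\{|Y(y)-Y(y')|>t^\eps2^{i/2}2^{-j/3},\ \rho\le2^i\}\le2\exp(-t^{2\eps}2^{j/3}/2).
\]
Sum over $i\le2t^2$, $j$ and $y,y'$, and use dyadic chaining.
\end{proof}

Fix $D$ and a rectangle $R_0$, and let $M$ be the maximum of $|Z(D\cap R)|$ over
rectangles $R\subset R_0$. By (\ref{ito}), part (b) applies to the four sides of $R$,
with $\rho=CtM^2$. Since $t^{1/2}(t^{-3})^{1/3}=t^{-1/2}$, we get
\begin{equation}\label{net}
 M\le2\max\{|Z(D\cap R)|:R\subset R_0\mbox{ has its corners in a net}\}
 \quad\mbox{w.o.p.}
\end{equation}
The same holds if one corner of $R$ is kept fixed on both sides of (\ref{net}).

\subsection{Small values}

\begin{lem}\label{small}
Let $Y=\sum_{n\ge0}I_n$ be the chaos expansion of a nonzero real functional of a white
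noise. If $\sum4^nEI_n^2\le M\,EY^2$, then for every $p$,
\[
 E\big|\log(Y^2/EY^2)\big|^p\le C(p,M).
\]
\end{lem}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11]{Le}. It states that if $f$ is analytic on
$\{|\zeta|\le2eR\}$, $f(0)=1$ and $0<\alpha<1$, then
$\log|f|\ge-C\log(e/\alpha)\log\max|f|$ on $\{|\zeta|\le R\}$, outside discs whose radii
sum to at most $\alpha R$. Applying it along a chain of discs gives the following.
Suppose that $f$ is $2\pi$-periodic, analytic and bounded by $e^r$ on
$\{|{\rm Im}\,\zeta|\le1/4\}$, and that $|f|\ge e^{-r}$ at some real point. Then
\begin{equation}\label{cartan}
 {\rm Leb}\{\theta\in[0,2\pi]:|f(\theta)|<\exp(-r^{3/2})\}\le Ce^{-c\sqrt r}.
\end{equation}

Let $EY^2=1$. The upper tail of $\log Y^2$ is controlled by Markov's inequality. Let
$q(r)$ be the supremum of $P\{|Y|<e^{-r}\}$ over all such $Y$ with the given $M$.
Hypercontractivity gives $\|Y\|_4\le2\sqrt M$, so $q(1)<1$ by the Paley-Zygmund
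inequality.

Let $W'$ be an independent copy of $W$, and $f(\theta)=Y(W\cos\theta+W'\sin\theta)$.
This is a stationary process with second moment function $\sum EI_n^2\cos^n\theta$.
Its Fourier coefficients therefore satisfy
\[
 \sum_jE|\hat f_j|^2\cosh j=\sum_nEI_n^2(\cosh1)^n\le M.
\]
Hence $f$ has a version which is analytic on $\{|{\rm Im}\,\zeta|\le1/4\}$, and whose
supremum there has second moment at most $CM$. Since $f(0)$ and $f(\pi/2)$ are
independent, (\ref{cartan}) and Fubini's theorem give
\[
 q(r^{3/2})\le q(r)^2+C_Me^{-c\sqrt r}.
\]
The limit of the nonincreasing function $q$ is less than $1$ and at most its own
square, so it is $0$. Take $r_0$ large and $r_{j+1}=r_j^{3/2}$. By induction,
$q(r_j)\le2^{-1-2^j}$. Thus $q$ decays faster than any power.
\end{proof}

Call a Borel set $S$ {\em thin} if, whenever $z\le z'$ belong to $S$, the rectangle
$[z,z']$ is contained in $S$ and has area at most $1$. Let $E_S$ denote integration
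over the noise in $S$, with the rest of the noise held fixed.

\begin{lem}\label{thin}
Let $S$ be thin, and let $Z(D)=\sum I_n$ be the chaos expansion with respect to the
noise in $S$. Then, with absolute constants,
\[
 \sum_n4^nE_SI_n^2\le C\,E_SZ(D)^2,\qquad
 E_S\big|F(D)-\tfrac12\log E_SZ(D)^2\big|^p\le C_p .
\]
\end{lem}

\begin{proof}
The points of a chain that lie in $S$ are consecutive. So for $n\ge1$, the kernel of
$I_n$ on chains $z_1<\dots<z_n$ in $S\cap D$ is $U(z_1)V(z_n)$, where
\begin{equation}\label{UV}
 U(z)=Z((D\setminus S)_{\le z}),\qquad V(z)=Z((D\setminus S)_{\ge z}).
\end{equation}
Integrating out the intermediate points gives $E_SI_{n+2}^2\le E_SI_2^2/n!^2$. This
proves the first bound, and the second follows from Lemma \ref{small}.
\end{proof}

Lemma \ref{small} also applies directly to (\ref{Z}). It shows that $Z(D)\ne0$ a.s.,
and that the moments of $F(D)$ are bounded in terms of the area $|D|$.

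By Lorentz invariance, the law of $F(a,b)$ depends only on $\tau=\tau(b-a)$. Let
$m(\tau)$ be its mean. Since $EZ(a,b)^2\le e^\tau$, we have $m(\tau)\le\tau/2$.

\begin{prop}\label{conc}
(a) If $D\subset\{0\le\T\le s\}$, then $\|F(D)-EF(D)\|_p\le C_p\sqrt{1+s}$. Moreover,
$\|F(a,b)-m(\tau)\|_p\le C_p\sqrt{1+\tau}$.

(b) We have $m(\tau)\ge c\tau-C$ with $c>0$. Consequently $F(a,b)\gtrsim0$.
\end{prop}

\begin{proof}
(a) The slabs $S=\{k\le\T<k+1\}$ are thin, so $\|F-E_SF\|_p\le C_p$. Reveal the slabs
in order and apply Burkholder's inequality. For a rectangle, first boost it to a square.

(b) Let $b=\langle\tau,0\rangle$ with $\tau\ge2K$, where $K>1$ is a constant. The set
$S=\{z\in[0,b]:|[z,b]|\le1\}$ is thin. Sorting chains by their last point,
\[
 Z(0,b)=Z([0,b]\setminus S)+\int_SZ(0,z)W(dz),\quad\mbox{so}\quad
 E_SZ(0,b)^2\ge E_S\int_SZ(0,z)^2dz.
\]
The set $S'=S\cap[b-(K,K),b]$ has area $1+2\log K$, and $\tau-2K\le\tau(z)\le\tau$ on
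it. By Lemma \ref{thin} and two uses of Jensen's inequality,
\[
 2m(\tau)+C\ge E\log\int_{S'}Z(0,z)^2dz\ge\log(1+2\log K)+2\inf_{[\tau-2K,\tau]}m .
\]
Since $C$ does not depend on $K$, we can fix $K$ so that
$m(\tau)\ge1+\inf_{[\tau-2K,\tau]}m$ for all $\tau\ge2K$. The locally bounded function
$m(\tau)-\tau/(4K)$ satisfies the same inequality with $1/2$ in place of $1$. Its
infimum over any interval $[0,T]$ with $T\ge2K$ is therefore its infimum over $[0,2K]$.
This gives the linear bound. Together with (a), it shows that the negative part of
$F(a,b)$ has uniformly bounded moments.
\end{proof}

\section{Last passage representation}\label{lpp}

For $a\le b$, set
\[
 L(a,b)=\max\{F(a',b'):a\le a'\le b'\le b\}.
\]
This is nonnegative and continuous, and it increases with the rectangle $[a,b]$.

\begin{thm}\label{rep}
For deterministic $a\le b$, we have $F(a,b)\approx L(a,b)$. There is a constant
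$\gamma\in(0,\frac12]$ such that the following hold simultaneously.
\begin{itemize}
\item[(a)] If $a\le z\le b$, then $L(a,z)+L(z,b)\lesssim L(a,b)$.
\item[(b)] Every line $\{\T={\rm const}\}$ or $\{\xi={\rm const}\}$ that meets $[a,b]$
contains a point $z\in[a,b]$ with $L(a,b)\lesssim L(a,z)+L(z,b)$.
\item[(c)] $|L(a,b)-\gamma\tau(b-a)|\prec1+\tau(b-a)^{1/2}$.
\item[(d)] Let $a\le b$ and $a'\le b'$, with $\T(a)=\T(a')$ and $\T(b)=\T(b')$. If
$\X(a)\le\X(a')$ and $\X(b')\le\X(b)$, then
$L(a,b)+L(a',b')\lesssim L(a,b')+L(a',b)$.
\end{itemize}
\end{thm}

\begin{proof}
{\em Step 1: continuity.} If corresponding sides of the rectangles $R$ and $R'$ are at
distance $O(t^{-2})$, then
\begin{equation}\label{cont}
 \|F(R)-F(R')\|_p\le C_p .
\end{equation}
By symmetry, it is enough to move the right side from $\xi$ to
$\xi'\in[\xi,\xi+t^{-2}]$. If $R$ has width at most $t^{-2}$, both areas are at most $1$
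and (\ref{cont}) is clear. Otherwise, let $S$ be the part of $R'$ to the right of
$\xi-t^{-2}$. The functions (\ref{UV}) are the same for $R$ and $R'$, and depend on
$\eta$ only. So the $n$-th chaos components have conditional second moments whose ratio
lies in $[1,2^n]$. Lemma \ref{thin} now gives (\ref{cont}).

{\em Step 2: superadditivity.} Let $S\subset D$ be a square of side $t^{-2}$. By Lemma
\ref{thin},
\[
 E_S\int_S(\nabla_zZ(D))^2dz=\sum_nnE_SI_n^2\le CE_SZ(D)^2 .
\]
Markov's inequality and Lemma \ref{thin} give
$\frac12\log\int_S(\nabla_zZ(D))^2dz\lesssim F(D)$. By (\ref{der}) and Jensen's
inequality,
\begin{equation}\label{aver}
 \frac1{|S|}\int_S\big(F(D_{\le z})+F(D_{\ge z})\big)dz\lesssim F(D).
\end{equation}
With (\ref{cont}) and Minkowski's inequality, this yields
$F(a,z)+F(z,b)\lesssim F(a,b)$ for deterministic $a\le z\le b$. (If $[a,b]$ contains no
such square, all three terms are $\approx0$.) Using this twice, together with
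$F\gtrsim0$, we get $F(R)\lesssim F(a,b)$ for each $R\subset[a,b]$. By (\ref{net}),
$L(a,b)\approx F(a,b)$.

Every rectangle lies between two nearby rectangles with corners in a net (the inner one
may be empty, in which case $L=0$). Since $L$ is monotone, (\ref{cont}) shows that,
simultaneously, moving $a$ and $b$ by $O(t^{-3})$ changes $L(a,b)$ by an amount
$\prec1$. It is therefore enough to prove (a), (b) and (c) for deterministic points and
lines. In particular, (a) is proved.

{\em Step 3: proof of (b).} The line cuts $D=[a,b]$ into a past part $D^-$ and a future
part $D^+$. Let $M\ge1$ be the maximum of $e^{L(a,z)+L(z,b)}$ on the line. Sorting
chains by their last point in $D^-$ and their first point in $D^+$, we find
\begin{gather*}
 Z(D)=1+\int_{D^+}Z(z',b)W(dz')+\int_{D^-}G(z)W(dz),\\
 G(z)=Z(a,z)+\int_{D^+}1_{\{z\le z'\}}Z(a,z)Z(z',b)W(dz').
\end{gather*}
Both integrands over $D^+$, as well as $Z(a,z)$, are bounded by $M$. Given the noise in
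$D^-$, the function $G$ is the final value of a backward martingale in $L^2(D^-)$. Lemma
\ref{mart}(a) gives $\int G^2\prec t^4M^2$. Given the noise in $D^+$, the integral of
$G$ is a forward martingale. Applying the lemma to both integrals in the first line, we
get $Z(D)^2\prec t^4M^2$. This proves (b).

{\em Step 4: proof of (c).} Let $\bar m(\tau)=EL(0,\langle\tau,0\rangle)$. This function
is nondecreasing, and $\bar m(\tau)=m(\tau)+O(\tau^\eps)$ as $\tau\to\infty$. By (a),
$\bar m(\tau+\tau')\ge\bar m(\tau)+\bar m(\tau')-C(1+\tau+\tau')^{1/2}$. The
superadditive lemma with errors \cite{dBE} shows that $\gamma=\lim\bar m(\tau)/\tau$
exists. Proposition \ref{conc}(b) and the bound $m(\tau)\le\tau/2$ give
$0<\gamma\le\frac12$.

Cut $[0,\langle2\tau,0\rangle]$ at time $\tau$. Wherever the cut point is, both pieces
have proper time at most $\tau$. So (b) and Proposition \ref{conc}(a), applied on a net,
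give $\bar m(2\tau)\le2\bar m(\tau)+O(\tau^{1/2+\eps})$. We already have the reverse
bound. Summing over the scales $2^j\tau$ gives
$\bar m(\tau)=\gamma\tau+O(\tau^{1/2+\eps})$, and (c) follows from Proposition
\ref{conc}(a).

{\em Step 5: proof of (d).} The segments $ab$ and $a'b'$ cross, so $a\le b'$ and
$a'\le b$. If $\T(b-a)\le1$, the claim follows from (c). Otherwise, let $z$ and $z'$ be
the points given by (b) at the middle time, for $[a,b]$ and $[a',b']$ respectively. If
$\X(z')\le\X(z)$, the first halves satisfy the hypothesis of (d). If not, the second
halves do. In either case, (d) for these halves and (a) imply (d) for the original
points, with four more error terms. The induction has $O(\log t)$ steps.
\end{proof}

The solution $u$ corresponds to a point-to-line problem. For $\T(a)\le s$, let
\[
 H(a,s)=\max\{L(a,b):b\ge a,\ \T(b)=s\}.
\]
Call $D$ an {\em $s$-triangle} if $\Delta_{s-1}\subset D\subset\Delta_s$ and
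$[0,z]\subset D$ for all $z\in D$. For such a set and $z\in\Delta_s$, put
\[
 \varphi(z)=Z(0,z),\quad \psi(z)=Z(D_{\ge z}),\quad
 \Phi(z)=\max_{z'\le z}\varphi(z')^2,\quad \Psi(z)=\max_{z'\ge z}\psi(z')^2 .
\]
By (\ref{der}), $\nabla Z(D)=\varphi\psi$ on $D$.

\begin{prop}\label{line}
(a) Simultaneously, $|H(a,s')-H(a,s)-\gamma(s'-s)|\prec1+|s'-s|^{1/2}$.

(b) For each $z\in\Delta_s$, $\log|\psi(z)|\approx H(z,s)$. In particular,
$F(D)\approx H(0,s)$. Simultaneously in $z$, we have $\frac12\log\Phi(z)\approx L(0,z)$
and $\frac12\log\Psi(z)\approx H(z,s)$.

(c) Let $\ell=\lceil t^\kappa\rceil$ with $0<\kappa<1$ fixed. W.o.p., for $i=1,2$ and all
$a\le b$ with $\T(b-a)\ge t/10$ and $|\X(b-a)|\le\T(b-a)/2$,
\[
 \min\{L(a,b+\ell e_i),\,L(a-\ell e_i,b)\}\ge L(a,b)+c\ell .
\]
Moreover, $H(a-\ell e_i,s)\ge H(a,s)+c\ell$ whenever $s-\T(a)\ge t/10$.
\end{prop}

\begin{proof}
(a) Let $s<s'$. For the lower bound, extend an optimal $b$ by $\langle s'-s,0\rangle$.
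For the upper bound, cut at time $s$. In both cases, use Theorem \ref{rep}(c).

(b) By (\ref{ito}) and Lemma \ref{mart}(a), $\log|\psi(z)|\lesssim H(z,s)$. If
$\T(z)\ge s-2$, both sides are $\approx0$. Otherwise, take $b\ge z$ in a net of the line
$\{\T=s-2\}$. Apply (\ref{aver}) to $D_{\ge z}$ and the square with lower corner $b$.
For $z'$ in this square, $D_{\ge z'}$ has area at most $2$. So
$F(z,b)\lesssim\log|\psi(z)|$, by (\ref{cont}). Maximize over $b$ and use (a). The
statements on $\Phi$ and $\Psi$ follow from (\ref{net}) and monotonicity.

(c) Let $a_0=a$, and let $a_{k+1}$ be the point given by Theorem \ref{rep}(b) at the
middle time of $[a_k,b]$. Put $T_k=\T(b-a_k)$ and $v_k=\X(b-a_k)/T_k$, and stop when
$\ell\le T_n<2\ell$. The second derivative of $\sqrt{1-v^2}$ is at most $-1$. Therefore
\[
 \tfrac12T_k(v_{k+1}-v_k)^2\le\tau(b-a_k)-\tau(a_{k+1}-a_k)-\tau(b-a_{k+1})
 \prec T_k^{1/2}.
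\]
Summing over $k$ gives $|v_n-v_0|\prec\ell^{-1/4}$, so $|v_n|\le2/3$ w.o.p. Both
coordinates of $b-a_n$ then lie in $[\ell/6,2\ell]$, and Theorem \ref{rep}(c) gives
$L(a_n,b+\ell e_i)\ge L(a_n,b)+2c\ell$. Since $n=O(\log t)$, we also have
$L(a,b)\lesssim L(a,a_n)+L(a_n,b)$. The bound on $L(a,b+\ell e_i)$ now follows from
Theorem \ref{rep}(a), and the bound on $L(a-\ell e_i,b)$ by the symmetry $z\mapsto-z$.
Finally, by Theorem \ref{rep}(c), an optimal $b$ for $H(a,s)$ satisfies
$|\X(b-a)|\le\T(b-a)/2$.
\end{proof}

\section{Response to a change of variance}\label{resp}

Fix a small $\kappa>0$, and set
\[
 \ell=\lceil t^\kappa\rceil,\qquad h=\ell^{-70},\qquad\delta=h^{30}.
\]
For $s\in[t,t+\ell]$ and $z\in\Delta_s$, let $\gap(z)=H(0,s)-L(0,z)-H(z,s)$. This is the
price of forcing the optimal path through $z$. Define
\[
 \pi(w)=\sup_{t/4\le r\le3t/4}
 P\{\gap(\langle r,x\rangle)\le2\ell\mbox{ for some }x\mbox{ with }|x|\ge w\}.
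\]
The next theorem says that if optimal paths are confined, then the values of $F$ in two
nearby Lorentz frames must differ.

\begin{thm}\label{main}
For every large $t$, there is $s\in[t,t+\ell]$ with the following property. If
$t^{1/2}\le w\le t^{4/5}$ and $\pi(w)\le h^{18}$, then for $\theta=20w/t$,
\[
 E\,|F(\Delta_s)-F(B_\theta\Delta_s)|\ge\delta^2\,(t/w)^{1/2}.
\]
\end{thm}

We prepare the proof with three lemmas.

\subsection{The solution in a thin strip}

Let $D$ be an $s$-triangle. Call $z=(\xi,\eta)$ {\em central} if $t/6\le\xi\le t/3+1$ and
$|\X(z)|\le t/20$. By Proposition \ref{line}(b) and (c), w.o.p. all central points
satisfy
\begin{equation}\label{decay}
 \Phi(z-\ell e_i)\le t^{-2}\Phi(z),\qquad\Psi(z+\ell e_i)\le t^{-2}\Psi(z),
 \qquad i=1,2.
\end{equation}
So far, we know $|\varphi|$ and $|\psi|$ only up to factors $\exp(t^\eps)$. The first
lemma improves this to powers of $\ell$.

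\begin{lem}\label{local}
For each central point $z=(\xi,\eta)$, the following hold w.o.p.
\begin{itemize}
\item[(a)] $|\varphi(z')-\varphi(z'')|\le\ell\,|z'-z''|^{1/3}\Phi(z)^{1/2}$ for all
$z',z''\le z$ with $|z'-z''|\le1$. In particular,
$\Phi(z-(\ell^{-4},\ell^{-4}))\ge\Phi(z)/2$.
\item[(b)] $\varphi(\xi,\cdot)^2\ge\ell^{-16}\Phi(z)$ on at least three quarters of the
interval $[\eta-\ell^{-4},\eta]$.
\end{itemize}
The same holds for $\psi$ and $\Psi$, with the order reversed.
\end{lem}

\begin{proof}
By (\ref{ito}), $\varphi$ is a martingale in each coordinate. The densities of its
horizontal and vertical quadratic variations are
\[
 q_1(\xi',\eta')=\int_0^{\eta'}\varphi(\xi',y)^2dy,\qquad
 q_2(\xi',\eta')=\int_0^{\xi'}\varphi(y,\eta')^2dy .
\]
By (\ref{decay}), both are at most $2\ell\Phi(z)$ on $[0,z]$. Also,
$\int_{[0,z]}\varphi^2\le2\ell^2\Phi(z)$ and $\Phi(z)\ge t^2$. Part (a) now follows from
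Lemma \ref{mart}(b).

Fix $\eta'\in[\eta-\ell^{-4},\eta]$. The martingale $\varphi(\cdot,\eta')$ on $[0,\xi]$
has quadratic variation $A=\int_{[0,(\xi,\eta')]}\varphi^2$. By (\ref{net}), and Lemma
\ref{mart}(a) at each point of the net, $\Phi(\xi,\eta')\prec1+A$. Hence
$A\ge\ell^{-1/8}\Phi(z)$ w.o.p. The local times of this martingale are at most
$\ell^{1/8}A^{1/2}/4$ w.o.p. So at least half of $A$ is accumulated while
$\varphi^2\ge\ell^{-1/4}A$, and this requires a set of length at least
$A/(4\ell\Phi(z))$. Consequently, w.o.p.,
\begin{equation}\label{q2}
 q_2(\xi,\eta')\ge\frac{\ell^{-1/4}A^2}{4\ell\,\Phi(z)}\ge\ell^{-2}\Phi(z).
\end{equation}
By Fubini's theorem and Markov's inequality, w.o.p. the set of $\eta'$ in our interval
for which (\ref{q2}) fails has length at most $\ell^{-4}/8$.

The local times of $\varphi(\xi,\cdot)$ on $[0,\eta]$ are at most
$\ell^{3/2}\Phi(z)^{1/2}$ w.o.p. This martingale therefore accumulates quadratic
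variation at most $2\ell^{-13/2}\Phi(z)$ while $\varphi^2<\ell^{-16}\Phi(z)$. By
(\ref{q2}), the corresponding part of our interval has length at most
$2\ell^{-9/2}+\ell^{-4}/8\le\ell^{-4}/4$. This proves (b). For $\psi$, use the backward
equation in (\ref{ito}), with all integrals restricted to $D$.
\end{proof}

Now fix $\xi_0\in[t/6,t/3]$ and $h'\in[h/2,2h]$, and put $s_0=s-h'$. For $0<v\le1$, let
\[
 D_v=\{z\in\Delta_{s_0+v}:\min(\xi,\xi_0)+\eta\le s_0\}.
\]
This $(s_0+v)$-triangle is obtained by cutting $\Delta_{s_0}$ along $\{\xi=\xi_0\}$ and
inserting a rectangle of width $v$. On $\Delta_{s_0+v}\setminus D_v$ we have
$\xi\le t/3+1$, hence $\tau(z)\le0.95t$. The difference $Z(\Delta_{s_0+v})-Z(D_v)$ is
the stochastic integral of $\varphi$ over this set. By Lemma \ref{mart}(a), Theorem
\ref{rep}(c) and Proposition \ref{line},
\begin{equation}\label{same}
 |F(\Delta_{s_0+v})-F(D_v)|\le e^{-ct}\quad\mbox{w.o.p.}
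\end{equation}

Take $D=D_{h'}$, and let $S=[\xi_0,\xi_0+h']\times[0,s_0-\xi_0]$ be the inserted strip.
Let $Z(D)=\sum I_n$ be the chaos expansion with respect to the noise in $S$. Its kernels
are given by (\ref{UV}). They involve only
$U(\eta)=\varphi(\xi_0,\eta)$ and $V(\eta)=\psi(\xi_0+h',\eta)$, which do not depend on
$\xi$. Rescaling the strip therefore gives
\begin{equation}\label{widen}
 Z(D_{\sigma^2h'})\overset{\rm law}=\sum_n\sigma^nI_n .
\end{equation}
Set $\varsigma^2=E_SI_1^2=h'\int U^2V^2d\eta$ and $\Gamma=\{z:\gap(z)\le\ell\}$. A
{\em cell} is a square of the grid $\delta\IZ^2$.

\begin{lem}\label{strip}
The following hold w.o.p.
\begin{itemize}
\item[(a)] $\varsigma>0$, and $E_SI_n^2\le h^{(n-1)/2}\varsigma^2$ for all $n\ge2$.
\item[(b)] $\int_{S\setminus\Gamma}(\varphi\psi)^2\le h^{19}\varsigma^2$.
\item[(c)] $\sum_Q|Q|\,(\osc_Q\varphi\psi)^2\le h^{19}\varsigma^2$, where the sum is over
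the cells $Q\subset S\cap\{|\X|\le t/30\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $J_j$ be the intervals of the grid $\ell^{-4}\IZ$ that meet
$[\xi_0-t/25,\xi_0+t/25]$, and let $J$ be their union. Let $\Phi_j$ and $\Psi_j$ be the
maxima of $\Phi$ and $\Psi$ on $S_j=[\xi_0,\xi_0+h']\times J_j$. Apply Lemma \ref{local}
at the corners of each $S_j$. It shows that $U^2V^2\ge\ell^{-32}\Phi_j\Psi_j/4$ on at
least half of $J_j$. Hence
\begin{equation}\label{harn}
 \sum_j|J_j|\,\Phi_j\Psi_j\le8\ell^{32}\int U^2V^2d\eta .
\end{equation}
Recall that $\frac12\log(\Phi\Psi)\approx H(0,s)-\gap$. By Theorem \ref{rep}(c),
$\gap(\xi_0,\eta)\ge ct$ for $\eta\notin J$, and an optimal endpoint for $H(0,s)$ has
$\xi>\xi_0$. By Theorem \ref{rep}(b), some point of $\{\xi=\xi_0\}$ has $\gap\prec1$. So
(\ref{harn}) implies $\log\varsigma\gtrsim H(0,s)$. This proves (b), because
$\log|\varphi\psi|\lesssim H(0,s)-\ell$ off $\Gamma$.

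For (a), we have
\[
 E_SI_{n+2}^2=\frac{(h')^{n+2}}{(n+2)!}\iint_{\eta<\eta'}U(\eta)^2V(\eta')^2
 \frac{(\eta'-\eta)^n}{n!}\,d\eta\,d\eta' .
\]
Bound the last fraction by $\ell^ne^{(\eta'-\eta)/\ell}$. By monotonicity,
$U(\eta)^2V(\eta')^2$ is at most the value of $\Phi\Psi$ at either of the points
$(\xi_0,\eta)$, $(\xi_0,\eta')$. So the pairs outside $J^2$ contribute at most
$\ell^ne^{-ct}\int U^2V^2$ to the double integral. For $\eta'\in J$, iterating
(\ref{decay}) gives
\[
 \int_{\eta\in J,\ \eta<\eta'}U(\eta)^2e^{(\eta'-\eta)/\ell}d\eta
 \le C\ell\,\Phi(\xi_0,\eta').
\]
By (\ref{harn}), the double integral is at most $C\ell^{n+33}\int U^2V^2$. Therefore
$E_SI_{n+2}^2\le(h\ell^{35})^{n+1}\varsigma^2$, which is (a).

Finally, Lemma \ref{local}(a) gives
$(\osc_Q\varphi\psi)^2\le C\ell^2\delta^{2/3}\Phi_j\Psi_j$ for $Q\subset S_j$. By
(\ref{harn}), the sum in (c) is at most $C\ell^{34}h^{20}\varsigma^2$.
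\end{proof}

\subsection{Integration by parts}

For a symmetric Hilbert-Schmidt operator $K$, let $\mathcal W(K)$ be the double Wiener
integral of its kernel. In the next lemma, $\cT(K)$ is the finite part of
$-E[(\nabla Y,K\nabla Y)/Y^2]$, up to a negligible error.

\begin{lem}\label{ibp}
Let $Y_\sigma=\sum_{n\ge0}\sigma^nI_n$, where $I_n$ belongs to the $n$-th chaos,
$\|I_1\|_2=1$, and $\|I_n\|_2\le\beta^{n-1}$ for $n\ge2$. Let $Y=Y_1$. For small $\beta$,
there is a linear functional $\cT$ on bounded symmetric operators with the following
properties. They hold for every $k$ and $\beta\le\beta_0(k)$, with constants that do
not depend on the $I_n$.
\begin{itemize}
\item[(a)] If $\|K\|\le3$, then $|\cT(K)|\le C\,\big(E|(\nabla Y,K\nabla Y)|\big)^{1/6}$.
\item[(b)] For $1\le\sigma\le9/8$,
\[
 E\log|Y_\sigma|-E\log|Y|=(\sigma-1)\cT({\rm Id})+O\big((\sigma-1)^2+\beta^k\big).
\]
\item[(c)] If $K$ is Hilbert-Schmidt and $(K,\nabla^2Y)=0$ a.s., then
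\[
 E[\mathcal W(K)\log|Y|]=\cT(K)+O(\beta^k\|K\|_{HS}).
\]
\end{itemize}
\end{lem}

\begin{proof}
Write $I_1=W(e)$, and let $\partial$ be the derivative in the direction $e$. Let
$\|\cdot\|_{j,p}$ be the Gaussian Sobolev norms \cite{Nu}. By hypercontractivity,
$Y_\sigma-I_0-\sigma I_1$ and its $\sigma$-derivatives are $O(\beta)$ in each of these
norms. Choose $\chi\in C_c^\infty((\frac12,\frac32))$ equal to $1$ on
$[\frac34,\frac54]$, and put $\zeta_\sigma=\chi(\partial Y_\sigma)$ and $\zeta=\zeta_1$.
By Markov's inequality, $1-\zeta_\sigma$ and its $\sigma$-derivatives are $O(\beta^k)$ in
each Sobolev norm.

For $0<\alpha\le1$, let $\phi(y)=\frac12\log(\alpha+y^2/EY^2)$. By Lemma \ref{small},
$\|\phi(Y_\sigma)\|_p\le C_p$, uniformly in $\alpha$, $\sigma$ and $I_0$. Let $G$ be a
smooth random variable that vanishes on $\{\partial Y_\sigma\le\frac12\}$. Integration
by parts in the variable $I_1$ gives
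\begin{equation}\label{parts}
 E[\phi^{(j)}(Y_\sigma)G]=E[\phi(Y_\sigma)\cD^jG],\qquad
 \cD G=(I_1-\partial)\Big(\frac G{\partial Y_\sigma}\Big).
\end{equation}
By H\"older's inequality, (\ref{parts}) is at most $C\|G\|_{j,2}$ in absolute value.
Also $E\cD G=0$. Taking $\sigma=1$ and $G_K=(\nabla Y,K\nabla Y)$, we may thus define
\[
 \cT(K)=\lim_{\alpha\to0}E[\phi''(Y)\,\zeta\,G_K]=E[\log|Y|\;\cD^2(\zeta G_K)].
\]
If $\|K\|\le3$, the Sobolev norms of $G_K$ are bounded. Part (a) follows from
\[
 \|G\|_{2,2}\le C\|G\|_2^{1/2}\|G\|_{4,2}^{1/2},\qquad
 \|G\|_2\le\|G\|_1^{1/3}\|G\|_4^{2/3},
\]
applied to $G=\zeta G_K$.

For (b), let $f(\sigma)=E[\phi(Y_\sigma)\zeta_\sigma]=E\phi(Y_\sigma)+O(\beta^k)$. By
(\ref{parts}), $|f''|\le C$, and every term that contains a derivative of
$\zeta_\sigma$ is $O(\beta^k)$. Since $\sum nI_n$ is the divergence of $\nabla Y$,
\[
 f'(1)=E\Big[\phi'(Y)\,\zeta\sum_nnI_n\Big]+O(\beta^k)
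 =E[\phi''(Y)\,\zeta\,\|\nabla Y\|^2]+O(\beta^k).
\]
Use Taylor's formula and let $\alpha\to0$.

For (c), use $E[\mathcal W(K)\phi(Y)\zeta]=E(K,\nabla^2(\phi(Y)\zeta))$. The term
containing $\nabla^2Y$ vanishes by hypothesis. The terms containing a derivative of
$\zeta$ are $O(\beta^k\|K\|_{HS})$ by (\ref{parts}), and so is the effect of removing
$\zeta$ on the left. What remains is $E[\phi''(Y)\zeta G_K]$. Let $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu(s)=EF(\Delta_s)$. By Proposition \ref{line},
$\mu(t+\ell)-\mu(t)\ge\gamma\ell/2$. Since $\ell/h^4$ is an integer, we can choose
$s\in[t,t+\ell]$ with
\begin{equation}\label{slope}
 \mu(s+h^4)-\mu(s)\ge\gamma h^4/2 .
\end{equation}

{\em Step 1: confinement in a strip.} For every strip $S$ as above,
\begin{equation}\label{exit}
 P\{\Gamma\cap S\not\subset\{|\X|\le w+1\}\}\le3h^{18}.
\end{equation}
Indeed, suppose that $z\in\Gamma\cap S$ and $\X(z)>w+1$. Then $\T(z)\le r=2\xi_0-w$. Cut
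an optimal rectangle for $H(z,s)$ at time $r$. By Theorem \ref{rep}, w.o.p. this gives
a point $z'\ge z$ with $\T(z')=r$ and $\gap(z')\le2\ell$. Its first coordinate is at
least $\xi_0$, so $\X(z')\ge w$. If instead $\X(z)<-w-1$, cut $[0,z]$ at time
$2\xi_0+w+1$. This gives $z'\le z$ with $\gap(z')\le2\ell$ and $\X(z')\le-w$. Both times
are deterministic and lie in $[t/4,3t/4]$, so (\ref{exit}) follows from
$\pi(w)\le h^{18}$.

{\em Step 2: the test variable.} For a rectangle $Q$, let $Q'$ and $Q''$ be its upper
left and lower right quarters. For a finite family $\cC$ of non-overlapping rectangles
in $S$, with union $T$, define a symmetric operator $K_\cC$ by
\[
 (f,K_\cC f)=\sum_{Q\in\cC}\frac{16}{|Q|}\int_{Q'}f\int_{Q''}f,
 \quad\mbox{so that}\quad
 \mathcal W(K_\cC)=\sum_{Q\in\cC}\frac{16}{|Q|}W(Q')W(Q'').
\]
The summands on the right are independent, with mean $0$ and variance $16$. We have
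\begin{equation}\label{form}
 |(f,K_\cC f)|\le2\|f1_T\|^2,\qquad
 |(f,({\rm Id}-K_\cC)f)|\le6\|f\|\,\|f-\Pi f\|,
\end{equation}
where $\Pi$ is the projection onto functions that are constant on each $Q\in\cC$ and
vanish off $T$. The second bound holds because the quadratic form vanishes at $\Pi f$.
No chain visits the interiors of both $Q'$ and $Q''$, so $(K_\cC,\nabla^2Z(D))=0$.

Let $\cG$ be the event in Lemma \ref{strip}(a). It depends only on the noise outside
$S$. On $\cG$, we apply Lemma \ref{ibp} conditionally on that noise, to
$Y=Z(D)/\varsigma$ with $\beta=h^{1/4}$. Note that $E_S\|\nabla Y\|^4\le C$ on $\cG$.
Taking $k$ large, and using (\ref{same}), we get for the families $\cC$ used below
\begin{equation}\label{cov}
 E[F(\Delta_s)\mathcal W(K_\cC)]=E[1_\cG\cT(K_\cC)]+O(h^2).
\end{equation}

{\em Step 3: the original frame.} Let $h'=h$ and $\xi_0\in h\IZ\cap[t/5,t/4]$. Let $\cC$
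consist of the cells in $S$ that meet $\{|\X|\le w+1\}$. Take $\sigma^2=1+h^3$. By
(\ref{same}), (\ref{widen}) and Lemma \ref{ibp}(b),
\[
 \mu(s+h^4)-\mu(s)=(\sigma-1)E[1_\cG\cT({\rm Id})]+O(h^6).
\]
Since $\sigma-1\le h^3/2$, (\ref{slope}) gives $E[1_\cG\cT({\rm Id})]\ge\gamma h-Ch^3$.

Outside the event in (\ref{exit}), Lemma \ref{strip}(b) and (c) give
$\|\nabla Y-\Pi\nabla Y\|^2\le2h^{19}$ w.o.p. On that event, we use the Cauchy-Schwarz
inequality. With (\ref{form}), we obtain
\[
 E\big[1_\cG\,|(\nabla Y,({\rm Id}-K_\cC)\nabla Y)|\big]\le Ch^9.
\]
By Lemma \ref{ibp}(a) and Jensen's inequality,
$E[1_\cG|\cT({\rm Id}-K_\cC)|]\le Ch^{3/2}$. So (\ref{cov}) yields
\begin{equation}\label{frame1}
 E[F(\Delta_s)\mathcal W(K_\cC)]\ge\gamma h-Ch^{3/2}.
\end{equation}

{\em Step 4: the boosted frame.} Let $\cC'=B_{-\theta}\cC$. By Lorentz invariance,
\[
 E[F(B_\theta\Delta_s)\mathcal W(K_\cC)]=E[F(\Delta_s)\mathcal W(K_{\cC'})].
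\]
The family $\cC'$ lies in the strip with parameters $e^{-\theta}\xi_0$ and
$h'=e^{-\theta}h$, to which Steps 1 and 2 apply. The points of $T$ have $\T\ge t/3$ and
$|\X|\le w+2$. Their images therefore have $|\X|\ge\theta t/3-2(w+2)>w+1$. By
(\ref{exit}), Lemma \ref{strip}(b) and the first bound in (\ref{form}), in the new strip
we have $E[1_\cG|(\nabla Y,K_{\cC'}\nabla Y)|]\le Ch^9$. As before, this gives
\begin{equation}\label{frame2}
 |E[F(B_\theta\Delta_s)\mathcal W(K_\cC)]|\le Ch^{3/2}.
\end{equation}

{\em Step 5: summation.} Let $\Sigma$ be the sum of the variables $\mathcal W(K_\cC)$
over all $\xi_0\in h\IZ\cap[t/5,t/4]$. There are at least $t/(21h)$ of them. By
(\ref{frame1}) and (\ref{frame2}),
\[
 E\big[(F(\Delta_s)-F(B_\theta\Delta_s))\,\Sigma\big]\ge\gamma t/30 .
\]
The variable $\Sigma$ belongs to the second chaos and involves $O(tw/\delta^2)$ cells.
Hence $|\Sigma|\prec(tw)^{1/2}/\delta$, and the theorem follows.
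\end{proof}

\section{Fluctuation and wandering exponents}\label{expo}

In both proofs below, we fix $\eps\in(0,\frac1{100})$ and take $\kappa=\eps/5000$, so
that $h^{18}\ge\delta^2\ge t^{-\eps}$ for large $t$. We let $s$ be the time given by
Theorem \ref{main}. Since $\eps$ is arbitrary, it is enough to prove the lower bounds
with $\eps$ replaced by a fixed multiple of $\eps$.

\begin{thm}\label{fluct}
For every $\eps>0$, all large $t$ and all $x\in\IR$,
\[
 t^{1/5-\eps}\le E\big|\log|u(t,x)|-E\log|u(t,x)|\big|
 \le\big(\Var\log|u(t,x)|\big)^{1/2}\le Ct^{1/2}.
\]
\end{thm}

\begin{proof}
The upper bound is Proposition \ref{conc}(a). Let $H=H(0,s)$, and set
\[
 v=\ell^2+E|H-EH|,\qquad w=t^{1/2+\eps}v^{1/2}.
\]
Since $v\le Ct^{1/2}$, we have $t^{1/2}\le w\le t^{4/5}$.

We estimate $\pi(w)$. Fix $r\in[t/4,3t/4]$, and let
\[
 M=\max_{0\le y\le r-w}\big[L(0,\langle r,w+y\rangle)+H(\langle r,w+y\rangle,s)\big].
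\]
The two terms depend on the noise before and after time $r$ respectively. Let
$\rho=\sqrt{r^2-w^2}$, and let $B$ be the boost that maps $\langle r,w\rangle$ to
$\langle\rho,0\rangle$. Boost the first part of the noise and translate the second. This
shows that $M$ has the same law as
\[
 M'=\max_{0\le y\le r-w}
 \big[L(0,B\langle r,w+y\rangle)+H(\langle\rho,y\rangle,s-r+\rho)\big].
\]
Since $0\le r-\rho\le w$, we have in the causal order
\[
 B\langle r,w+y\rangle=\langle\rho-yw/\rho,\ yr/\rho\rangle\le\langle\rho,y\rangle .
\]
Theorem \ref{rep}(a) gives $M'\lesssim H(0,s-r+\rho)$. Now $r-\rho\ge w^2/(2t)$, so by
Proposition \ref{line}(a), $M'\le H-\gamma w^2/(3t)$ w.o.p.

If $M\ge H-2\ell$, then $H\le EH-\gamma w^2/(7t)$ or $M\ge EH-\gamma w^2/(6t)$. By the
above and Markov's inequality, each of these events has probability at most $Cvt/w^2$.
The points with $\X\le-w$ are handled by reflection. Thus
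$\pi(w)\le Ct^{-2\eps}\le h^{18}$.

We have $F(\Delta_s)\approx H$, and $F(B_\theta\Delta_s)$ has the same law as
$F(\Delta_s)$. So Theorem \ref{main} gives
\[
 2v\ge t^{-\eps}(t/w)^{1/2}=t^{1/4-3\eps/2}\,v^{-1/4}.
\]
Hence $v\ge ct^{1/5-6\eps/5}$. By Proposition \ref{line},
$E|F(\Delta_t)-H|\le C\ell$, which completes the proof.
\end{proof}

\begin{thm}\label{super}
For every $\eps>0$ and all large $t$,
\[
 \sup_{t/4\le r\le2t}E|X_r|\ge t^{3/5-\eps}.
\]
On the other hand, $P\{|X_t|>t^{3/4+\eps}\}=O(t^{-k})$ for every $k$.
\end{thm}

\begin{proof}
Let $r\in[t/4,2t]$. Since $F\le L$, and $F\approx L$ on a net,
\begin{equation}\label{peak}
 L(0,\langle r,X_r\rangle)\approx H(0,r).
\end{equation}
By Theorem \ref{rep}(c), $r-\sqrt{r^2-X_r^2}\prec t^{1/2}$. Hence $|X_r|\prec t^{3/4}$,
which is the upper bound.

For the lower bound, set
\[
 R=\ell\,t^{1/2}+\sup_{t/4\le r\le2t}E|X_r|,\qquad \theta_0=R/t,\qquad w=t^{2\eps}R .
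\]
By the upper bound, $t^{1/2}\le w\le t^{4/5}$.

{\em Step 1: changing the frame.} Let
$H^\theta(r)=\max\{L(0,B_\theta b):b\ge0,\ \T(b)=r\}$. This is a stationary process in
$\theta$. The point $B_{-\theta}\langle r,x\rangle$ has time coordinate
$r\cosh\theta-x\sinh\theta$. Apply Proposition \ref{line}(a) in the boosted frame, and
absorb its error term using $R^2/t\ge\ell^2$. For each $|\theta|\le\theta_0$, we find
that w.o.p., for all $|x|\le r$,
\begin{equation}\label{tilt}
 L(0,\langle r,x\rangle)\le H^\theta(r)-\gamma x\sinh\theta
 +\tfrac\gamma2|x\sinh\theta|+CR^2/t .
\end{equation}
Take $x=X_r$ and use (\ref{peak}). This gives $E(H^0(r)-H^\theta(r))^+\le CR^2/t$. The
difference has mean zero, so its $L^1$-norm satisfies the same bound. By stationarity
and the triangle inequality,
\begin{equation}\label{lip}
 E|H^\theta(r)-H^0(r)|\le C|\theta|R\qquad\mbox{for }|\theta|\ge\theta_0 .
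\end{equation}

Call $b$ a {\em good endpoint} for $a$ if $L(a,b)\ge H(a,\T(b))-3\ell$. Let $N_r$ be the
largest value of $|x|$ for which $\langle r,x\rangle$ is a good endpoint for $0$. Use
(\ref{tilt}) with $\theta=\pm\theta_0$, according to the sign of $x$. W.o.p.,
\[
 \tfrac\gamma2\theta_0N_r\le\max_\pm|H^{\pm\theta_0}(r)-H^0(r)|+CR^2/t .
\]
By (\ref{lip}), $EN_r\le CR$.

{\em Step 2: intermediate times.} We claim that $\pi(w)\le CR/w$. Fix
$r\in[t/4,3t/4]$ and let $a=\langle r,w\rangle$. Apply Step 1 at the times $s$ and $s-r$,
and use translation invariance. Outside an event of probability $CR/w$, all good
endpoints for $0$ at time $s$ have $\X<w/2$, and all good endpoints for $a$ at time $s$
have $\X>w/2$.

Suppose that, nevertheless, $z=\langle r,x\rangle$ satisfies $x\ge w$ and
$\gap(z)\le2\ell$. Let $b_z$ and $b_a$ be optimal endpoints for $H(z,s)$ and $H(a,s)$.
By Theorem \ref{rep}(a), w.o.p. $b_z$ is a good endpoint for $0$. Hence
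$\X(b_z)<w/2<\X(b_a)$, whereas $\X(a)\le\X(z)$. Theorem \ref{rep}(d) gives
\[
 L(a,b_a)+L(z,b_z)\lesssim L(a,b_z)+L(z,b_a)\le L(a,b_z)+L(z,b_z).
\]
So $b_z$ is also a good endpoint for $a$, which is a contradiction. The case $x\le-w$ is
symmetric, and the claim follows.

{\em Step 3: conclusion.} We now have $\pi(w)\le Ct^{-2\eps}\le h^{18}$. Since
$F(B_\theta\Delta_s)\approx H^\theta(s)$, Theorem \ref{main} and (\ref{lip}) with
$\theta=20w/t$ give
\[
 t^{-\eps}(t/w)^{1/2}\le CwR/t .
\]
That is, $R^{5/2}\ge ct^{3/2-4\eps}$. Hence $R\ge ct^{3/5-8\eps/5}$. This is much larger
than $\ell\,t^{1/2}$, so the theorem is proved.
\end{proof}

\begin{rem}
The proof uses the definition of $X_r$ only through (\ref{peak}). By (\ref{cont}) and
Jensen's inequality on intervals of length $t^{-2}$, we have
$\frac12\log\int g(r,x)^2dx\approx H(0,r)$. So (\ref{peak}) also holds for a point drawn
from the density proportional to $g(r,\cdot)^2$. The bounds (\ref{res2}) therefore hold
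as well for
\[
 E\left[\frac{\int|x|\,g(r,x)^2\,dx}{\int g(r,x)^2\,dx}\right]
\]
in place of $E|X_r|$. In contrast, $E\,g(r,x)^2=\sum_n(r^2-x^2)^n/(4^nn!^2)$ is
concentrated on $|x|=O(r^{1/2})$. The mean intensity thus spreads diffusively, while the
normalized intensity of a single realization is superdiffusive.
\end{rem}

\end{document}
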